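\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mo}{\mathcal{M}^{\circ}}
\newcommand{\Rg}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\PN}{\mathbf{P}_N}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\be}{\beta}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
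\newcommand{\om}{\omega}
\newcommand{\les}{\lesssim}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Stochastic quantization of LCFT up to the endpoints]
{Stochastic quantization of Liouville conformal field theory up to the critical coupling and the Seiberg bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Langevin equation of Liouville conformal field theory on a closed surface, with coupling constant $\be$ and insertions of weights $a_\ell$. Oh, Robert, Tzvetkov and Wang (2020) solved it when $\be^2<2$ and $\be^2+2\be a_\ell<4$, and predicted that it can be solved for $\be<2$ and $a_\ell<Q=\frac2\be+\frac\be2$. (i) We prove global well-posedness and convergence of the truncated dynamics for all $0<\be\le2$ and $a_\ell\le Q$, both endpoints included. For larger weights the truncated dynamics still converge, to the solution with weights $\min(a_\ell,Q)$. (ii) We show that there is a stationary solution exactly when these reduced weights satisfy the first Seiberg bound. In that case the Liouville quantum gravity measure is reversible, it has a spectral gap, and the law of the solution converges to it in total variation.
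\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Stochastic quantization of LCFT}
Let $\M$ be a connected, closed, orientable Riemannian surface, with volume $dx$, scalar curvature $\Rg$ and Euler characteristic $\chi(\M)$. Fix $\nu,\be>0$, put $Q=\frac2\be+\frac\be2$, and mark $L\ge0$ distinct points $x_\ell\in\M$ with weights $a_\ell\in\R$. Liouville conformal field theory (LCFT) is built on the Liouville quantum gravity (LQG) measure, formally
\[
d\rho\propto\exp\Big(-\frac1{4\pi}\int_\M|\nabla\phi|^2+\jb{J,\phi}-\nu\int_\M e^{\be\phi}\Big)D\phi,
\qquad J=\sum_{\ell=1}^La_\ell\dl_{x_\ell}-\frac Q{4\pi}\Rg .
\]
The problem of stochastic quantization is to solve the Langevin equation
\begin{equation}\label{SQE}
\LL u+\lambda e^{\be u}=\tfrac12J+\xi,\qquad \LL=\partial_t-\tfrac1{4\pi}\Delta,\qquad\lambda=\tfrac12\nu\be,
\end{equation}
where $\xi=\partial_tW$ is a space-time white noise, and to show that $\rho$ is its equilibrium.

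The measure was constructed in \cite{DKRV,DRV,GRV} for $\be<2$, and also at the critical coupling $\be=2$ (see \cite{GRV}), under the first and second Seiberg bounds
\[
\sigma:=\jb{J,1}=\sum_{\ell=1}^La_\ell-Q\chi(\M)>0\qquad\text{and}\qquad\max_\ell a_\ell<Q .
\]
The endpoint $a_\ell=Q$ was treated on the sphere in \cite{DKRV2}.

Less is known about the dynamics. Garban \cite{Gar} introduced \eqref{SQE} and solved it for small $\be$ on the sphere and the torus. Oh, Robert, Tzvetkov and Wang \cite[Theorem 1.4]{ORTW} proved global well-posedness and invariance of $\rho$ on every $\M$ when $\sigma>0$ and
\begin{equation}\label{old}
\be^2<2,\qquad\be^2+2\be\max_\ell a_\ell<4 .
\end{equation}
They predicted that \eqref{old} can be relaxed to $\be<2$ and $\max_\ell a_\ell<Q$ \cite[Remark 1.7]{ORTW}. On the flat torus, with a mass and without insertions, the range $\be^2<2$ is due to \cite{HKK1,ORW}, and Hoshino, Kawabi and Kusuoka \cite{HKK2} reached $\be<2$. Superpositions of exponentials on the torus were studied by Kusuoka and Nagoji \cite{KN}. Chevyrev and Hofstetter \cite{CH} recently treated such superpositions in the whole subcritical range, with an arbitrary mass, again without insertions.

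To our knowledge, \eqref{old} has not been improved in the presence of insertions, and the equation with $\be=2$ has not been solved in any geometry. In this paper we treat all $0<\be\le2$ and all real weights.

\subsection{The truncated measure and the truncated equation}
Let $G$ be the mean-zero Green's function of $-\Delta$. Let $\mu$ be the law of the Gaussian free field $X$ with covariance $2\pi G$. It is carried by $H^s=H^s(\M)$ for every $s<0$. We write $\bar\phi$ for the spatial average of $\phi$, and $\Mo=\M\setminus\{x_1,\dots,x_L\}$.

For $N\ge3$ put $\PN=e^{N^{-2}\Delta}$ and
\begin{equation}\label{MN}
M_N(\phi)=\zeta_N\,e^{-\pi\be^2C_{\mathbf P}}N^{-\frac{\be^2}2}e^{\be\PN\phi},\qquad
\zeta_N=\begin{cases}1&\text{if }\be<2,\\ \sqrt{\log N}&\text{if }\be=2.\end{cases}
\end{equation}
Here $C_{\mathbf P}$ is the constant used in \cite{ORTW}; its value plays no role. For $\be<2$ this is the regularization of \cite{ORTW}, and at $\be=2$ we have added the Seneta--Heyde factor of critical chaos \cite{DRSV2}. We identify functions with measures by means of $dx$. Set
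\[
\V_N(\phi)=\nu M_N(\phi)(\M),\qquad J_N=\sum_\ell a_\ell\PN\dl_{x_\ell}-\frac Q{4\pi}\Rg .
\]
If $\sigma>0$, the truncated LQG measure is the probability measure
\[
d\rho_N(\phi)\propto e^{\jb{J_N,\phi}-\V_N(\phi)}\,d\mu(X)\,dc,\qquad\phi=X+c,\quad c\in\R .
\]
The truncated equation, which makes sense for any $\sigma$, is
\begin{equation}\label{SQEN}
\LL u_N+\lambda\PN M_N(u_N)=\tfrac12J_N+\xi,\qquad u_N(0)=u_0 .
\end{equation}

\subsection{Stochastic dynamics and invariance of the measure}
We call an initial datum \emph{admissible} if it has the form $u_0=X+h$, where $X$ has law $\mu$, $h$ is an $L^2(\M)$-valued random variable, and $(X,h)$ is independent of $\xi$. The joint law of $X$ and $h$ is arbitrary. Note that $h$ may contain a random constant and any combination of the functions $G(x_\ell,\cdot)$.

Let $\Psi$ solve the linear equation $\LL\Psi=\frac12J+\xi$ with $\Psi(0)=u_0$. We shall see that $M_N(\Psi(t))$ converges vaguely on $\Mo$, in $dt\otimes\Prob$-measure, to a Radon measure $\Theta_t$ which charges no set of zero capacity. We do not require $\Theta$ to be integrable in time or near the punctures. Put
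\[
S(t)=e^{\frac t{4\pi}\Delta},\qquad\I F(t)=\int_0^tS(t-t')F_{t'}\,dt' .
\]
As in \cite{DPD,Gar,ORTW}, solutions are defined through the remainder $\Psi-u$.

\begin{definition}\label{DEF}
A process $u$ solves \eqref{SQE} on $[0,T]$ if, almost surely, there is a finite positive measure $F=F_t\,dt$ on $[0,T]\times\Mo$ such that $v=\Psi-u$ satisfies
\[
v=\I F\qquad\text{and}\qquad F_t=\lambda e^{-\be v(t)}\Theta_t\quad\text{for a.e. }t .
\]
\end{definition}

The first identity forces $e^{-\be v(t)}\in H^1$ for a.e.\ $t$ (Lemma \ref{LEM:pot}), and the product in the second is taken with the quasi-continuous representative. Thus no regularity is assumed beyond finiteness of the mass of the nonlinearity.

We write $a_\ell^\flat=\min(a_\ell,Q)$. A superscript $\flat$ on any other object means that it is formed with these reduced weights.

\begin{theorem}\label{THM:GWP}
Let $0<\be\le2$, $\nu>0$ and $a_1,\dots,a_L\in\R$. Let $u_0$ be admissible, and let $T>0$ and $s<0$.

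\textup{(i)} If $a_\ell\le Q$ for all $\ell$, then \eqref{SQE} has a pathwise unique solution $u$ on $[0,T]$, and $u_N\to u$ in probability in $C([0,T];H^s)$. In particular $u$ is an adapted function of $(u_0,\xi)$. The nonlinearity is the chaos of the solution itself: $M_N(u(t))\to e^{-\be v(t)}\Theta_t$ vaguely on $\Mo$, in $dt\otimes\Prob$-measure.

\textup{(ii)} For arbitrary weights, $u_N$ converges in the same sense to the solution $u$ of \eqref{SQE} with the weights $a^\flat_\ell$.
\end{theorem}

The datum in \eqref{SQEN} may be replaced by $X+h_N$ with $h_N\to h$ in $L^2$ in probability, because the flow is a contraction in $L^2$. The data of \cite{ORTW} correspond to $h_N=c+2\pi\sum_\ell a_\ell\PN G(x_\ell,\cdot)$.

\begin{theorem}\label{THM:inv}
Let $0<\be\le2$, $\nu>0$ and $a_1,\dots,a_L\in\R$, and let $u$ denote the limit in Theorem \ref{THM:GWP}. Assume that
\begin{equation}\label{Seib}
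\sigma^\flat=\sum_{\ell=1}^L\min(a_\ell,Q)-Q\chi(\M)>0 .
\end{equation}

\textup{(i)} The measures $\rho_N$ converge weakly on $H^s$, $s<0$, to a probability measure $\rho$. This limit depends continuously on the weights, and only through the $a_\ell^\flat$. If $\max_\ell a_\ell<Q$, it is the usual LQG measure, given by \eqref{LQG} below.

\textup{(ii)} The measure $\rho$ is the law of an admissible datum, and the solution with this datum is stationary and reversible. There is $\gamma>0$ such that this solution satisfies
\[
\big|\Cov\big(f(u(0)),g(u(t))\big)\big|\le e^{-\gamma t}\sqrt{\Var_\rho f\,\Var_\rho g},\qquad f,g\in L^2(\rho),\quad t\ge0 .
\]

\textup{(iii)} For every admissible datum, the law of $u(t)$ converges to $\rho$ in total variation as $t\to\infty$.

If \eqref{Seib} fails, no admissible datum gives a stationary solution.
\end{theorem}

With the smallest possible number of insertions in each genus, we obtain the following.

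\begin{corollary}
Equation \eqref{SQE} is globally well-posed, with $\rho$ as its equilibrium, for all $0<\be\le2$ in each of these cases:
\begin{enumerate}
\item[(i)] $\M$ has genus at least two and $L=0$;
\item[(ii)] $\M$ is a torus, $L=1$ and $0<a_1\le Q$;
\item[(iii)] $\M$ is a sphere, $L=3$, $\max_\ell a_\ell\le Q$ and $a_1+a_2+a_3>2Q$.
\end{enumerate}
\end{corollary}

\begin{remark}
The weights relevant to random planar maps are $a_\ell=\be$. On the torus, \eqref{old} then requires $\be<\sqrt{4/3}$. On the sphere with three such insertions, the first Seiberg bound reads $\be>\sqrt2$, so \eqref{old} never holds. At $\be=2$ we have $Q=2$, and these examples lie at both endpoints at once.
\end{remark}

\begin{remark}
Theorem \ref{THM:GWP} (ii) shows that the bound $a_\ell\le Q$ is optimal for the approximation \eqref{SQEN}: the truncated nonlinearity develops an atom at $x_\ell$ which cancels the excess weight. The same phenomenon is known for the deterministic equation $-\Delta u+e^u=c\dl$ \cite{Vaz,BMP}, whose threshold $c=4\pi$ corresponds to $a_\ell=\frac2\be$. The noise moves the threshold to $Q$.

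As for $\be$, we show in Appendix \ref{SEC:A} that with $\zeta_N=1$ the limit is linear for every $\be\ge2$. We do not study the stronger renormalizations which lead to atomic chaos for $\be>2$.
\end{remark}

\subsection{Scheme of the proof}
The arguments of \cite{ORTW,HKK2,CH} start from the chaos of the linear solution, as an element of a space $L^p_tB^{-r}_{p,p}$ with $p>1$. If $\be=2$, or if some $a_\ell\ge\frac2\be$, the mass of this chaos has infinite expectation. We therefore use it only at fixed times and away from the punctures, and obtain all integrability from the nonlinear equation.

The input at fixed time is the following. Let $\A=H^1\cap L^\infty$, with norm $\|f\|_\A=\|f\|_{H^1}+\|f\|_{L^\infty}$. For a finite signed measure $\theta$, put
\[
\|\theta\|_*=\sup\big\{|\jb{\theta,f}|:\ f\in C^\infty(\M),\ \|f\|_\A\le1\big\}.
\]

\begin{proposition}\label{PROP:GMC}
Let $0<\be\le2$. There is a finite measure $M(X)$, almost surely of full support, such that $\|M_N(X)-M(X)\|_*\to0$ in probability.
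\end{proposition}

The convergence of $M_N(X)$ as a measure comes from known results, and the point is the norm. We prove the proposition by a truncated second moment computation in the style of \cite{Ber,DRSV1,DRSV2}. That critical chaos charges no polar set goes back to Rhodes and Vargas \cite{RV}.

The norm $\|\cdot\|_*$ suffices because $e^{-\be v}\in L^2_t\A$ whenever $v$ is the heat potential of a finite positive measure. This is a truncation estimate of Boccardo--Gallou\"et type \cite{BG}. Uniqueness follows from monotonicity by a form of Kato's inequality, as in \cite{HKK2,CH}.

It remains to control the concentration of $M_N(u_N)$ at exceptional times and at the punctures. We first do so for a stationary solution, whose zero mode is pinned by a quadratic potential. The chaos is more integrable under the interacting measure than under $\mu$, a fact also used in \cite{HKK2}. Log-concavity, through an inequality of Harg\'e \cite{Har}, gives a recursion for the mean mass of small balls around $x_\ell$, and this recursion produces the threshold $Q$ (Proposition \ref{PROP:mass}). An energy estimate then transfers the information to all admissible data. It is analogous to the entropy bound in \cite{CH}, with the stationary nonlinear solution in place of the linear one. Finally, we deduce the convergence of $\rho_N$ from that of the dynamics and from a spectral gap which is uniform in $N$. For general results in the opposite direction, which give convergence in law of the dynamics once log-concave measures converge, see \cite{ASZ}.

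Section \ref{SEC:back} collects some tools. Section \ref{SEC:GMC} contains the estimates at fixed time. Theorems \ref{THM:GWP} and \ref{THM:inv} are proved in Sections \ref{SEC:GWP} and \ref{SEC:inv}.

\section{Background material}\label{SEC:back}

Throughout, $n=\lfloor\log N\rfloor$. We write $d$ for the geodesic distance and $|\theta|$ for the total variation norm of a measure $\theta$. Constants do not depend on $N$, and they are locally uniform in the weights. The proofs apply unchanged if the weights in $J_N$ are replaced by sequences $a_\ell^N\to a_\ell$. We use this only for the continuity statement in Theorem \ref{THM:inv} (i).

\subsection{The Green's function and the heat flow}
Uniformly for $x,y\in\M$ and $0<t\le2$,
\begin{equation}\label{Green}
2\pi e^{t\Delta}G(x,y)=-\log\big(d(x,y)+\sqrt t\big)+O(1).
\end{equation}
This is \cite[Corollary 2.12]{ORTW} for $t=2N^{-2}$, and the general case follows from $|\partial_te^{t\Delta}G|\les t^{-1}$. In particular \eqref{Green} applies to the covariance $C_N=2\pi\PN^2G$ of $\PN X$. Moreover, $C_N\to2\pi G$ locally uniformly off the diagonal, and $C_N(x,x)-\log N$ converges uniformly \cite[Lemma 2.10]{ORTW}. We also use the smoothing estimate
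\begin{equation}\label{smooth}
\|S(t)\theta\|_{H^r}\les t^{-\frac{1+r}2}|\theta|,\qquad r>-1,\quad0<t\le T,
\end{equation}
and the exponential decay of $S(t)$ on distributions of mean zero.

\subsection{Diffuse measures and heat potentials}
Capacity means $H^1$-capacity, and ``q.e.'' means outside a set of zero capacity. A measure is \emph{diffuse} if it charges no set of zero capacity. We recall three facts from \cite[Chapter 2]{FOT}. Every $f\in H^1$ has a quasi-continuous representative, which we always use. An a.e.\ inequality between quasi-continuous functions holds q.e. A convergent sequence in $H^1$ has a subsequence which converges q.e.

\begin{lemma}\label{LEM:dif}
\textup{(i)} A finite positive measure which is a $\|\cdot\|_*$-limit of smooth functions is diffuse.

\textup{(ii)} If $\theta$ is a finite signed diffuse measure, then $|\int f\,d\theta|\le\|f\|_\A\|\theta\|_*$ for all $f\in\A$.
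\end{lemma}

\begin{proof}
Let $E$ be compact and of zero capacity. There are smooth $0\le f_j\le1$, equal to $1$ on $E$, with $\|f_j\|_{H^1}\to0$. For a positive measure $\theta$ and a smooth function $g$, it follows that $\theta(E)\le\limsup_j\jb{\theta-g,f_j}\le\|\theta-g\|_*$. This proves (i). For (ii), note that $\|\PN f\|_\A\le\|f\|_\A$ and that $\PN f\to f$ q.e.\ along a subsequence, and use dominated convergence.
\end{proof}

\begin{lemma}\label{LEM:pot}
Let $F=F_t\,dt$ be a finite positive measure on $[0,T]\times\M$, and let $v=\I F$. Then $v\ge0$, $\|v(t)\|_{L^1}\le|F|$, $\|v\|_{L^1_TH^{1/2}}\les|F|$, and
\[
\int_0^T\|\nabla e^{-\eps v(t)}\|_{L^2}^2\,dt\le2\pi\eps|F|\qquad\text{for every }\eps>0 .
\]
\end{lemma}

\begin{proof}
The first three claims follow from the positivity of $S(t)$ and \eqref{smooth}. For the last, multiply the equation $\LL\PN v=\PN F$ by $1-e^{-2\eps\PN v}\in[0,1]$ and integrate over $[0,T]\times\M$. The time derivative contributes a nonnegative term, and the Laplacian contributes $(2\pi\eps)^{-1}\int_0^T\|\nabla e^{-\eps\PN v}\|_{L^2}^2dt$. The right-hand side is at most $|F|$. Now let $N\to\infty$.
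\end{proof}

\subsection{Some random walk estimates}
Let $(Z_k)_{k\ge0}$ be a random walk with standard Gaussian steps and $Z_0=0$. For $R\ge0$, the classical ballot estimates (see \cite[Section 2]{AS}) give
\begin{equation}\label{ballot0}
\Prob\big(\max_{j\le m}Z_j\le R\big)\les\frac{1+R}{(1+m)^{1/2}},\qquad
\Prob\big(\max_{j\le m}Z_j\le R,\ Z_m\ge-R\big)\les\frac{(1+R)^3}{(1+m)^{3/2}} .
\end{equation}
We need versions with the logarithmic barrier $\eta_k=5\log(1+k)$.

\begin{lemma}\label{LEM:ballot}
Let $E_{m,R}=\{Z_j\le R+\eta_j\text{ for all }j\le m\}$. Then $\Prob(E_{m,R})\les(1+R)^3(1+m)^{-1/2}$. Moreover, for $1\le k_0\le m$,
\[
\Prob\big(E_{m,R},\ Z_k\ge-R-\eta_k\text{ for some }k\in[k_0,m]\big)\le C_R\,k_0^{-1/4}m^{-1/2}.
\]
\end{lemma}

\begin{proof}
Suppose that $E_{m,R}$ holds and that the maximum over $[0,m]$ is attained at $k$. Then $\max_{j\le k}Z_j\le R+\eta_k$, $Z_k\ge0$, and the walk restarted at $k$ stays nonpositive. By \eqref{ballot0},
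\[
\Prob(E_{m,R})\les\sum_{k=0}^m\frac{(1+R+\eta_k)^3}{(1+k)^{3/2}(1+m-k)^{1/2}}\les\frac{(1+R)^3}{(1+m)^{1/2}} .
\]
Next suppose that $E_{m,R}$ holds and $Z_k\ge-R-\eta_k$. Since $\eta_{k+j}\le\eta_k+\eta_j$, the walk restarted at $k$ satisfies $E_{m-k,2R+2\eta_k}$. Hence the second probability is at most
\[
C\sum_{k=k_0}^m\frac{(1+R+\eta_k)^6}{(1+k)^{3/2}(1+m-k)^{1/2}}\le C_R\,k_0^{-1/4}m^{-1/2}.\qedhere
\]
\end{proof}

\section{GMC theory and the pinned LQG measure}\label{SEC:GMC}

\subsection{On Gaussian multiplicative chaos}
Cover $\M$ by the interiors of finitely many discs $D=\{|x|\le\frac14\}$, each taken in an isothermal chart containing $\{|x|\le2\}$. In such a chart, $2\pi G(x,y)+\log|x-y|$ is smooth. We use two known results on Gaussian multiplicative chaos (GMC).

\begin{enumerate}
\item[(A)] Let $X^N$ be the convolution of $X$, in the chart, with a smooth compactly supported mollifier at scale $N^{-1}$. For $0<\be\le2$, the measures $\zeta_N\exp(\be X^N-\frac{\be^2}2\Var X^N)dx$ converge vaguely in probability to a non-atomic measure of full support. See \cite{Ber} for $\be<2$, and \cite{DRSV1,DRSV2,JSW} or the survey \cite[Section 2]{Pow} for $\be=2$.
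\item[(B)] Consider two sequences of smooth centred Gaussian fields on $D$. Suppose that the difference of their covariances is uniformly bounded and tends to zero locally uniformly off the diagonal. Form their normalized exponentials with respect to the same sequence of reference measures. If one sequence of random measures converges in law to a non-atomic limit, then the other converges in law to the same limit \cite[Theorem 1.1]{JS}.
\end{enumerate}

\begin{lemma}\label{LEM:weak}
The measures $M_N(X)$ converge weakly, in probability, to a finite measure $M(X)$ of full support.
\end{lemma}

\begin{proof}
Let $\chi\ge0$ be smooth and supported in the interior of $D$. Let $\theta_N$ and $\theta_N'$ be the normalized exponentials of $\be\PN X$ and $\be X^N$ with respect to $\zeta_N\chi\,dx$. By (A), $\theta'_N\to\theta$ in probability for some $\theta$. By (B) and \eqref{Green}, $\theta_N\to\theta$ in law.

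To improve this, we use Cameron--Martin shifts, in the spirit of \cite{Sha}. Let $\Phi$ be a bounded continuous function of a measure, let $g$ be smooth, and put $f=2\pi Gg$. Then
\[
\E\big[e^{\jb{X,g}}\Phi(\theta_N)\big]=\E\big[e^{\jb{X,g}}\big]\,\E\big[\Phi(e^{\be\PN f}\theta_N)\big]\longrightarrow\E\big[e^{\jb{X,g}}\big]\,\E\big[\Phi(e^{\be f}\theta)\big].
\]
The same computation with $\theta'_N$ shows that the limit equals $\E[e^{\jb{X,g}}\Phi(\theta)]$. The exponentials are total in $L^2(\mu)$, so $\Phi(\theta_N)\to\Phi(\theta)$ weakly in $L^2(\mu)$. The norms converge too, so the convergence is strong. Thus $\theta_N\to\theta$ in probability. Finally, $\chi M_N(X)$ is $\theta_N$ times a deterministic function which converges uniformly to a positive limit.
\end{proof}

For $x\in D$ and an integer $k\ge0$, let $Z_k(x)$ be the average of $X$ on the circle $\{|\cdot-x|=e^{-k}\}$, minus its average on $\{|\cdot-x|=1\}$. Put $\tau_{x,k}(y)=\min(k,\log_+|x-y|^{-1})$, extended by zero outside the chart. Then $-\frac1{2\pi}\Delta\tau_{x,k}$ is the difference of the uniform measures on these two circles, so
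\[
\E\big[Z_k(x)\jb{X,f}\big]=\jb{\tau_{x,k}-\bar\tau_{x,k},f}.
\]
This has the following consequences.

First, $(Z_k(x))_k$ is a standard Gaussian walk, and $\E|Z_k(x)-Z_k(y)|^2\les e^k|x-y|$.

Second, let $|x-y|\ge2e^{-m}$ and $j\ge m$. Then $\tau_{y,j}$ is harmonic in the disc of centre $x$ and radius $e^{-m}$. It follows that the walks $(Z_k(x)-Z_m(x))_{k\ge m}$ and $(Z_k(y)-Z_m(y))_{k\ge m}$ and the pair $(Z_m(x),Z_m(y))$ are mutually independent.

Third, $\tau_{x,k}=-\log(d(x,\cdot)+e^{-k})+O(1)$. Using \eqref{Green} twice, we get
\begin{equation}\label{tilt}
\E\big[Z_k(x)\PN X(y)\big]=\min\big(k,\log|x-y|^{-1}\big)+O(1),\qquad x,y\in D,\quad k\le n .
\end{equation}

Define
\[
\Xi=\sup_{k\ge0}\,\sup_{x\in D}\,\big(Z_k(x)-2k-\eta_k\big).
\]
On a disc of radius $e^{-k}$, the expected supremum of $Z_k$ is $O(1)$ by Dudley's bound. By Gaussian concentration, this supremum exceeds $2k+r$ with probability $O(e^{-2k-2r})$. We can cover $D$ by $O(e^{2k})$ such discs, so
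\begin{equation}\label{Xi}
\Prob(\Xi>R)\les\sum_ke^{-2R-2\eta_k}\les e^{-2R}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{PROP:GMC}]
Write $M_N=M_N(X)$. Fix $k_0\ge1$ and take $n\ge k_0$. Call $x\in D$ good if $Z_k(x)\le2k-\eta_k$ for all $k\in[k_0,n]$. Let $M_N^{\rm g}$ and $M_N^{\rm b}$ be the restrictions of $M_N$ to the good points and to the other points of $D$.

\smallskip\noindent
\textbf{Step 1: the bad part.} We have $\E M_N(x)\les\zeta_N$. By \eqref{tilt}, weighting the probability by $M_N(x)$ shifts $Z_k(x)$ by a deterministic amount $\be k+O(1)$, for $k\le n$. If $\be<2$, this gives
\[
\E|M_N^{\rm b}|\les\sum_{k\ge k_0}\Prob\big(Z_k>(2-\be)k-\eta_k-C\big),
\]
which is the tail of a convergent series. If $\be=2$, Lemma \ref{LEM:ballot} gives
\[
\E\big[|M_N^{\rm b}|\ind_{\Xi\le R}\big]\le C_R\,\zeta_Nn^{-1/2}k_0^{-1/4}\le C_R'\,k_0^{-1/4}.
\]
By \eqref{Xi}, in both cases $|M_N^{\rm b}|\to0$ in probability as $k_0\to\infty$, uniformly in $N$.

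\smallskip\noindent
\textbf{Step 2: the good part.} In this step constants may depend on $k_0$. We claim that
\begin{equation}\label{energy}
\sup_N\E\iint\big(1+|\log d(x,y)|\big)^2M_N^{\rm g}(x)M_N^{\rm g}(y)\,dx\,dy<\infty .
\end{equation}
Given $x,y\in D$, let $m$ be the element of $[k_0,n]$ nearest to $\lceil\log(2/|x-y|)\rceil$. Then $\E[M_N(x)M_N(y)]\les\zeta_N^2e^{\be^2m}$. Weighting by $M_N(x)M_N(y)$ shifts both $Z_k(x)$ and $Z_k(y)$ by $\be(k+m)+O(1)$, for $m\le k\le n$.

If $\be<2$, we keep only the constraint on $Z_m(x)$ and obtain
\[
\E\big[M_N^{\rm g}(x)M_N^{\rm g}(y)\big]\les e^{\be^2m}\,\Prob\big(Z_m\le(2-2\be)m+C\big)\les e^{(\be^2-2(\be-1)_+^2)m}.
\]
Here $\be^2-2(\be-1)_+^2<2$.

If $\be=2$, put $Y_x=-Z_m(x)-2m$. After the shift, goodness of $x$ implies that $Y_x\ge\eta_m-C$ and that $Z_k(x)-Z_m(x)\le Y_x+C$ for $m\le k\le n$. The same holds at $y$. If $m<n$, then $|x-y|\ge2e^{-m}$, and the independence noted above applies. By \eqref{ballot0}, given $(Y_x,Y_y)$, the constraints on the increments have probability at most
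\[
C\,\frac{(1+|Y_x|)(1+|Y_y|)}{1+n-m}\le C\,\frac{(1+|Y_x|)^2+(1+|Y_y|)^2}{1+n-m}.
\]
This is trivially true for $m=n$ as well. The density of $Y_x$ at $r$ is at most $e^{-2m-2r}$. Therefore
\[
\E\big[M_N^{\rm g}(x)M_N^{\rm g}(y)\big]\les\frac{n\,e^{4m}}{1+n-m}\int_{\eta_m-C}^\infty(1+|r|)^2e^{-2m-2r}dr\les m\,e^{2m-\eta_m},
\]
where we used $n\le m(1+n-m)$.

In both cases the expectation is $O(m^{-4}e^{2m})$. The integral of $(1+|\log d|)^2$ over the pairs with a given $m$ is $O(m^2e^{-2m})$. Summing over $m$ proves \eqref{energy}.

\smallskip\noindent
\textbf{Step 3: conclusion.} For a bounded function $\theta\ge0$, the spectral theorem gives
\[
\|\theta-e^{t\Delta}\theta\|_{H^{-1}}^2\le\iint(G-e^{t\Delta}G)(x,y)\,\theta(x)\theta(y)\,dx\,dy .
\]
By \eqref{Green} and convergence off the diagonal, $|G-e^{t\Delta}G|/(1+|\log d|)^2\to0$ uniformly as $t\to0$. Partition $\M$ into Borel subsets of the discs $D$, and split $M_N$ on each of them into its good and bad parts. The norm $\|\cdot\|_*$ is dominated both by the $H^{-1}$ norm and by total variation. Steps 1 and 2 thus show that $\|M_N-e^{t\Delta}M_N\|_*\to0$ in probability as $N\to\infty$ and then $t\to0$.

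For fixed $t$, the functions $e^{t\Delta}M_N$ converge uniformly, in probability, by Lemma \ref{LEM:weak}. Hence $(M_N)$ is Cauchy in probability for $\|\cdot\|_*$. This norm is lower semicontinuous under weak convergence, so the limit is $M(X)$.
\end{proof}

The constant $Q$ enters through the small moments of the mass of a ball.

\begin{lemma}\label{LEM:ball}
For all $q\in(0,1)$, we have $\sup_N\E[M_N(X)(\M)^q]<\infty$. If $\dl>0$ and $q\be\le\dl$, then
\[
\E\big[M_N(X)(B(x,e^{-k}))^q\big]\le C_{q,\dl}\,e^{-q\be(Q-\dl)k},\qquad x\in\M,\quad0\le k\le n .
\]
\end{lemma}

\begin{proof}
For $\be<2$ the first claim follows from the bound on the first moment. For $\be\ge2$, the weighting in Step 1 above and Lemma \ref{LEM:ballot} give $\E[M_N(X)(D)\ind_{\Xi\le R}]\les(1+R)^3\zeta_Nn^{-1/2}$. By H\"older's inequality and \eqref{Xi},
\begin{equation}\label{moment}
\E\big[M_N(X)(D)^q\big]\le\sum_{R=0}^\infty\E\big[M_N(X)(D)\ind_{\Xi\le R}\big]^q\,\Prob(\Xi>R-1)^{1-q}\les\big(\zeta_Nn^{-1/2}\big)^q .
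\end{equation}

For the second claim, fix a small $r_0>0$. We may assume that $e^{-k}\le r_0$. Put $N'=\lceil3Ne^{-k}\rceil$. In normal coordinates at $x$, \eqref{Green} gives
\[
C_N(e^{-k}y,e^{-k}y')+C\ge k+C_{N'}(r_0y,r_0y'),\qquad|y|,|y'|\le1 .
\]
We realize the constants $C$ and $k$ as the variances of independent Gaussian variables added to the two fields. Kahane's inequality \cite{Kah} says that increasing the covariance decreases the expectation of a concave function of the total mass. It yields
\[
\E\big[M_N(X)(B(x,e^{-k}))^q\big]\les(\zeta_N/\zeta_{N'})^q\,e^{-2qk}e^{\frac{\be^2}2(q^2-q)k}\,\E\big[M_{N'}(X)(\M)^q\big].
\]
Since $\zeta_N^2\le(1+k)\zeta_{N'}^2$ and $2+\frac{\be^2}2=\be Q$, the claim follows.
\end{proof}

\subsection{The mean mass near a puncture}
By \eqref{Green}, we can fix $\kappa>0$ such that
\begin{equation}\label{kappa}
C_N+\kappa\ge1,\qquad\text{and}\qquad C_N(x,y)+\kappa\ge k+1\quad\text{if }d(x,y)\le2e^{-k},\ 0\le k\le n .
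\end{equation}
For $b\in\R$, let $\mu_b$ be the law of $X+c$, where $c$ is an independent Gaussian variable with mean $b$ and variance $\kappa$. The covariance kernel of $\mu_b$ is $2\pi G+\kappa$. The \emph{pinned LQG measure}
\[
d\rho_{N,b}(\phi)\propto e^{\jb{J_N,\phi}-\V_N(\phi)}d\mu_b(\phi)
\]
is a probability measure whatever the sign of $\sigma$. We denote its expectation by $\E_b$.

Harg\'e's inequality \cite[Theorem 1.1]{Har} states that a probability measure on $\R^m$ with a log-concave density with respect to a Gaussian measure is dominated by that Gaussian measure in the convex order, once both are centred. Since $\V_N$ is convex, we obtain
\begin{equation}\label{Harge}
\E_b\big[f(\phi-\E_b\phi)\big]\le\int f\,d\mu_0
\end{equation}
for every continuous convex $f$ on $H^s$ with at most exponential growth. Indeed, it suffices to compose $f$ and the density with spectral projections of finite rank, and to use dominated convergence.

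We now study the deterministic measure
\[
\om=\om_{N,b}=\nu\be\,\E_b[M_N(\phi)],
\]
whose mass is $|\om|=\be\E_b\V_N$. Fix $k_1\ge1$ such that the closed balls of radius $e^{-k_1}$ around the punctures are disjoint. From now on $N$ is so large that $n>k_1$.

\begin{proposition}\label{PROP:mass}
For every $\dl>0$ there are $C,\vartheta>0$ such that, for all $b\in\R$ and $k_1\le k\le n$,
\begin{align}
\om_{N,b}\big(B(x_\ell,e^{-k})\big)&\le(a_\ell-Q)_++2\dl+Ce^{\vartheta(b-\dl k)},\label{up}\\
|\om_{N,b}|&\le\sum_\ell(a_\ell-Q)_++2L\dl+Ce^{\vartheta b}.\label{total}
\end{align}
Moreover, for $k_1\le k<n$ and with constants independent of $b$,
\begin{align}
\om_{N,0}\big(B(x_\ell,e^{-k})\big)&\ge a_\ell-Q-Ck/n,\label{low}\\
\|\V_N\|_{L^2(\rho_{N,b})}+\|\bar\phi-b\|_{L^2(\rho_{N,b})}&\les1+|\om_{N,b}|.\label{L2}
\end{align}
\end{proposition}

\begin{proof}
\textbf{Step 1: the mean field.} Gaussian integration by parts gives
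\begin{equation}\label{mean0}
\E_b\phi=b+(2\pi G+\kappa)(J_N-\PN\om),
\end{equation}
where $2\pi G+\kappa$ acts as an integral kernel. Hence $\mathfrak m=\PN\E_b\phi$ satisfies
\begin{equation}\label{mean}
\mathfrak m(x)=b+\sum_\ell a_\ell C_N(x_\ell,x)-\int_\M\big(C_N(x,y)+\kappa\big)\,\om(dy)+O(1).
\end{equation}
We also get $\E_b\bar\phi-b=\kappa(\sigma-|\om|)$, and the variance of $\bar\phi$ is at most $\kappa$ by \eqref{Harge}. This bounds the second term in \eqref{L2}. Since $\partial_c\V_N=\be\V_N$, an integration by parts in $c$ gives
\[
\be\,\E_b[\V_N^2]=\E_b\big[\V_N\big(\be+\sigma-\kappa^{-1}(\bar\phi-b)\big)\big].
\]
The Cauchy--Schwarz inequality completes the proof of \eqref{L2}.

\smallskip\noindent
\textbf{Step 2: the mean field controls the mass.} Fix $q\in(0,1)$ with $q\be\le\dl$. For a Borel set $E$, the function $\phi\mapsto M_N(\phi)(E)$ is log-convex. Its $q$-th power is therefore convex, although $q<1$. By \eqref{Harge},
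\[
\E_b\big[M_N(\phi)(E)^q\big]\les e^{q\be\sup_E\mathfrak m}\,\E\big[M_N(X)(E)^q\big].
\]
For a random variable $Y\ge0$, H\"older's inequality gives $\E Y\le(\E Y^q)^{\frac1{2-q}}(\E Y^2)^{\frac{1-q}{2-q}}$. Apply this to $Y=M_N(\phi)(E)$, and use \eqref{L2} and Lemma \ref{LEM:ball}. With $\vartheta=q\be/(2-q)$, we find
\begin{equation}\label{key}
\om(E)\les(1+|\om|)\exp\Big(\vartheta\big[\sup_E\mathfrak m-(Q-\dl)k\big]\Big)
\end{equation}
whenever $E$ lies in a ball of radius $e^{-k}$ with $k\le n$. The same bound holds with $k=0$ for any $E$.

\smallskip\noindent
\textbf{Step 3: upper bounds.} Fix $\ell$. Put $B_k=B(x_\ell,e^{-k})$ for $k_1\le k\le n$, put $B_{n+1}=\emptyset$, and let $\om_k=\om(B_k)$. By \eqref{mean}, \eqref{Green} and \eqref{kappa},
\[
\mathfrak m\le b+(a_\ell-\om_k)k-|\om|+C\qquad\text{on }B_k\setminus B_{k+1}.
\]
Since $(1+|\om|)e^{-\vartheta|\om|}$ is bounded, \eqref{key} gives the implication
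\[
\om_k\ge(a_\ell-Q)_++2\dl\quad\Longrightarrow\quad\om_k-\om_{k+1}\les e^{\vartheta(b-\dl k)} .
\]
Sum these bounds from $k$ up to the first index at which the condition on the left fails. Such an index exists because $\om_{n+1}=0$. This proves \eqref{up}.

Outside the balls $B(x_\ell,e^{-k_1})$ we have $\mathfrak m\le b-|\om|+C$. By \eqref{key} with $k=0$, this region has mass $O(e^{\vartheta b})$, and \eqref{total} follows.

\smallskip\noindent
\textbf{Step 4: lower bound.} Take $b=0$, so that $|\om|\les1$. Jensen's inequality and $\zeta_N\ge1$ give
\[
1\gtrsim\om_n\gtrsim N^{-2-\frac{\be^2}2}\exp\big(\be\inf_{B_n}\mathfrak m\big).
\]
Thus $\inf_{B_n}\mathfrak m\le Qn+C$. Now let $x\in B_n$ and $k<n$. Then $C_N(x,y)\le n+C$ for all $y$, and $C_N(x,y)\le k+C$ for $y\notin B_k$. By \eqref{mean}, $\mathfrak m(x)\ge(a_\ell-\om_k)n-Ck$. Comparing the two bounds proves \eqref{low}.
\end{proof}

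\section{Proof of Theorem \ref{THM:GWP}}\label{SEC:GWP}

\subsection{The truncated dynamics}
The Langevin equation of the pinned measure is
\begin{equation}\label{pin}
\LL u^*+\lambda\PN M_N(u^*)=\tfrac12J_N+\xi-r,\qquad r(t)=\frac{\bar u^*(t)-b}{2\kappa\operatorname{Vol}(\M)} .
\end{equation}
Let $\TT^N_t$ be the transition semigroup of \eqref{SQEN}.

\begin{lemma}\label{LEM:trunc}
Fix $N$ and $s<0$, and let $f\in C_b(H^s)$.

\textup{(i)} Equations \eqref{SQEN} and \eqref{pin} are globally well-posed in $H^s$. The $L^2$ distance between two solutions of \eqref{SQEN} with the same noise is nonincreasing.

\textup{(ii)} The measure $\rho_{N,b}$ is reversible for \eqref{pin}. If $\sigma>0$, then $\rho_N$ is reversible for \eqref{SQEN}.

\textup{(iii)} We have $|\TT_1^Nf(\phi)|^2\le\exp(\|\phi-\phi'\|_{L^2}^2)\,\TT_1^N(f^2)(\phi')$.

\textup{(iv)} If $\sigma>0$, then $\Var_{\rho_N}(\TT^N_tf)\le e^{-2\gamma_Nt}\Var_{\rho_N}f$, with $\gamma_N^{-1}\les1+\Var_{\rho_N}\bar\phi$.
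\end{lemma}

\begin{proof}
In both equations the lower-order drift $\mathcal N$ is the gradient of a convex function, and $\mathcal N:H^s\to L^2$ is Lipschitz on bounded sets. This gives local well-posedness and the contraction property. Let $\Psi_N$ solve $\LL\Psi_N=\frac12J_N+\xi$ with the same datum as the solution $u$. By monotonicity, $\frac d{dt}\|u-\Psi_N\|_{L^2}\le\|\mathcal N(\Psi_N)\|_{L^2}$, so solutions are global.

Now replace $\V_N$ by $\V_N\circ\Pi_\Lambda$, where $\Pi_\Lambda$ projects onto the first $\Lambda$ eigenfunctions of $\Delta$. Each equation splits into a finite-dimensional gradient diffusion with a convex potential and independent Ornstein--Uhlenbeck processes. As $\Lambda\to\infty$, the solutions converge pathwise, by the local theory. The measures converge in total variation, and the moments of $\bar\phi$ converge. This follows by dominated convergence, since Jensen's inequality gives $\V_N(\Pi_\Lambda\phi)\ge c_Ne^{\be\bar\phi}$ with $c_N>0$. It is therefore enough to prove (ii)--(iv) for finitely many modes of the projected system, with constants independent of the dimension.

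In that setting (ii) is classical, and (iii) is Wang's Harnack inequality for convex potentials \cite{Wang}. Statement (iv) is equivalent to a Poincar\'e inequality. We prove it by conditioning on a noisy observation of the zero mode, a device similar to that of \cite{BB}.

Sample $\phi$ from $\rho_N$, and let $b$ be the sum of $\bar\phi$ and an independent centred Gaussian variable of variance $\kappa$. Given $b$, the law of $\phi$ is $\rho_{N,b}$. Its potential is uniformly convex, so $\Var_bf\les\E_b|\nabla f|^2$ by the Bakry--\'Emery criterion \cite{BGL}. Moreover,
\[
|\partial_b\E_bf|^2=\kappa^{-2}\Cov_b(f,\bar\phi)^2\le\kappa^{-1}\Var_bf .
\]
The law of $b$ is log-concave by Pr\'ekopa's theorem. Its Poincar\'e constant is thus at most $12\Var b$ \cite{Bob}. Consequently
\[
\Var_{\rho_N}f=\E[\Var_bf]+\Var(\E_bf)\le\big(1+12\kappa^{-1}\Var b\big)\E[\Var_bf]\les\big(1+\Var_{\rho_N}\bar\phi\big)\int|\nabla f|^2d\rho_N .\qedhere
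\]
\end{proof}

The next lemma shows that the truncated measures are laws of admissible data, with uniform bounds.

\begin{lemma}\label{LEM:couple}
There is a pair $(X,h^*)$ such that $X$ has law $\mu$, $X+h^*$ has law $\rho_{N,b}$, and
\[
\E\|h^*-b\|_{H^{1/2}}\les1+|\om_{N,b}|.
\]
If $\sigma>0$, the same holds for $\rho_N$, with $\E\|h^*\|_{H^{1/2}}\les1+\int|\bar\phi|\,d\rho_N$.
\end{lemma}

\begin{proof}
Take a stationary solution of \eqref{pin}, indexed by $t\in\R$. Let $\Pi$ be the projection onto distributions of mean zero. Duhamel's formula from time $-\infty$ reads
\[
\Pi u^*(0)=\int_{-\infty}^0S(-t)\Pi\,dW(t)+\int_{-\infty}^0S(-t)\Pi\big(\tfrac12J_N-\lambda\PN M_N(u^*(t))\big)dt .
\]
The first term has law $\mu$, and we call it $X$. By \eqref{smooth}, the expected $H^{1/2}$ norm of the second is $O(1+|\om_{N,b}|)$. The zero mode is controlled by \eqref{L2}. For $\rho_N$ we use \eqref{SQEN} instead, together with the identity $\be\int\V_N\,d\rho_N=\sigma$, which follows from an integration by parts in $c$.
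\end{proof}

Given an admissible datum $X+h$, we can enlarge the probability space and sample $h^*$ from its conditional law given $X$, independently of $\xi$. We will thus always realize these couplings with the given field $X$.

\subsection{The equation for the remainder}
This subsection is deterministic. Let $\Theta^N_t$ be smooth nonnegative functions on $\M$, and let $\Theta_t$ be positive Radon measures on $\Mo$, all measurable in $t$. Assume that, for a.e.\ $t\in[0,T]$,
\begin{equation}\label{H1}
\|\chi(\Theta^N_t-\Theta_t)\|_*\longrightarrow0\qquad\text{for all }\chi\in C_c^\infty(\Mo).
\end{equation}
By Lemma \ref{LEM:dif}, $\Theta_t$ is then diffuse. Given numbers $\alpha_\ell\ge0$, we look for a finite positive measure $F=F_t\,dt$ on $[0,T]\times\M$ such that
\begin{equation}\label{rem}
v=\I F,\qquad F_t=\lambda e^{-\be v(t)}\Theta_t+\sum_\ell\alpha_\ell\dl_{x_\ell}\quad\text{for a.e. }t .
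\end{equation}

\begin{proposition}\label{PROP:uniq}
Problem \eqref{rem} has at most one solution.
\end{proposition}

\begin{proof}
Let $(v_1,F^1)$ and $(v_2,F^2)$ be two solutions, and put $w=v_1-v_2$. The atoms cancel in $F^1-F^2$, so $F^1_t-F^2_t$ is diffuse for a.e.\ $t$. Let $j=\log\cosh$, so that $|j'|\le1$ and $0<j''\le1$. With $g_N=\PN j'(\PN w)$, we have
\begin{equation}\label{Kato}
\int_\M j(\PN w(t))+\frac1{4\pi}\int_0^t\!\!\int_\M j''(\PN w)|\nabla\PN w|^2=\int_0^t\!\!\int_\M g_N\,d(F^1-F^2).
\end{equation}
The right-hand side is bounded, because $|g_N|\le1$. Hence $g_N$ is bounded in $L^2_TH^1$, and it converges weakly in this space to $j'(w)$.

By Mazur's lemma, suitable convex combinations of the tails of $(g_N)$ converge strongly in $L^2_TH^1$. Along a subsequence, they converge in $H^1$ for a.e.\ time. Being bounded by $1$, they then converge in $L^1$ of any finite diffuse measure at each such time. We can thus pass to the limit in \eqref{Kato} by dominated convergence:
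\[
\int_\M j(w(t))\le\lambda\int_0^t\!\!\int_{\Mo}j'(v_1-v_2)\big(e^{-\be v_1}-e^{-\be v_2}\big)\,d\Theta_{t'}\,dt' .
\]
For a.e.\ $t'$, the integrand is quasi-continuous and nonpositive a.e. It is therefore nonpositive q.e., and so $\Theta_{t'}$-a.e. Hence $w=0$.
\end{proof}

\begin{lemma}\label{LEM:prod}
Let $0\le f_N\le1$ be bounded in $L^2_TH^1$ and converge to $f$ in $L^2_TL^2$. Then, for every $\chi\in C_c^\infty(\Mo)$,
\[
\int\chi f_N(t)\,d\Theta^N_t\longrightarrow\int\chi f(t)\,d\Theta_t\qquad\text{in measure on }[0,T].
\]
\end{lemma}

\begin{proof}
By Lemma \ref{LEM:dif} (ii), for any $N'$ the difference is bounded by
\[
\|f_N(t)\|_\A\|\chi(\Theta^N_t-\Theta_t)\|_*+\|(f_N-f)(t)\|_\A\|\chi(\Theta_t-\Theta_t^{N'})\|_*+\|(f_N-f)(t)\|_{L^2}\|\chi\Theta^{N'}_t\|_{L^2}.
\]
The $\A$ norms are bounded in $L^2(0,T)$. Let $N\to\infty$ and then $N'\to\infty$.
\end{proof}

Points have zero capacity. We can therefore fix smooth functions $0\le\psi^\ell_j\le1$, supported in $B(x_\ell,e^{-j})$ and equal to $1$ near $x_\ell$, such that $\|\psi_j^\ell\|_{H^1}\le1/j$.

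\begin{proposition}\label{PROP:stab}
Suppose that $v_N=\I\PN F_N$, where $F_N=\lambda e^{-\be\PN v_N}\Theta^N$. Put
\begin{equation}\label{epsNj}
\eps_{N,j}=\sum_\ell\int_0^T\Big|\int_0^t\jb{\PN F_N(t'),\psi^\ell_j}\,dt'-\alpha_\ell t\Big|\,dt .
\end{equation}
Assume that, along some sequence $N\to\infty$, the functions $t\mapsto\|F_N(t)\|_{L^1}$ are uniformly integrable and $\liminf_j\limsup_N\eps_{N,j}=0$. Then \eqref{rem} has a solution $v$, and $v_N\to v$ in $C([0,T];H^{-2})$ along this sequence.
\end{proposition}

\begin{proof}
By Proposition \ref{PROP:uniq}, we may pass to subsequences. Thus we can assume that $F_N$ converges weakly to a finite measure $F$. By uniform integrability, $F$ has the form $F_t\,dt$. Put $v=\I F$.

The coefficients of $v_N$ on the eigenfunctions of $\Delta$ are equicontinuous in time, and they converge to those of $v$. Since $v_N$ is bounded in $L^\infty_TL^1$, we get $v_N\to v$ in $C([0,T];H^{-2})$. Interpolation with the bound in $L^1_TH^{1/2}$ gives $\PN v_N\to v$ in $L^1_TL^2$.

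By Lemma \ref{LEM:pot}, we can now apply Lemma \ref{LEM:prod} to $f_N=e^{-\be\PN v_N}$. Together with uniform integrability, it shows that
\[
\jb{F_N(t),\chi}\longrightarrow\lambda\int\chi e^{-\be v(t)}d\Theta_t\quad\text{in }L^1(0,T),\qquad\chi\in C_c^\infty(\Mo).
\]
This identifies $F_t$ on $\Mo$. Finally, letting $N\to\infty$ and then $j\to\infty$ in \eqref{epsNj} gives $F([0,t]\times\{x_\ell\})=\alpha_\ell t$ for all $t$.
\end{proof}

\subsection{A priori bounds}
We return to the solution $u_N$ of \eqref{SQEN} with an admissible datum $X+h$. From now on,
\[
F_N=\lambda M_N(u_N),\qquad\alpha_\ell=\tfrac12(a_\ell-Q)_+,
\]
and $\eps_{N,j}$ is defined by \eqref{epsNj}. Let
\[
X_t=S(t)X+\int_0^tS(t-t')\Pi\,dW(t').
\]
This process is stationary with law $\mu$, and it is continuous in $H^s$ for all $s<0$.

\begin{proposition}\label{PROP:apriori}
\textup{(i)} There is a tight family of real random variables $A_N$ such that, for all Borel sets $I\subset[0,T]$ and all $R\ge1$,
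\[
\int_I\|F_N(t)\|_{L^1}dt\les A_N\big(e^{\be R}|I|^{1/2}+R^{-1}\big).
\]

\textup{(ii)} For each $s<0$ and each $t\le T$, the families $\|u_N\|_{C([0,T];H^s)}$ and $\|u_N(t)-X_t\|_{L^2}$ are tight.

\textup{(iii)} For every $\dl>0$, $\lim_j\limsup_N\Prob(\eps_{N,j}>\dl)=0$.
\end{proposition}

\begin{proof}
Let $u^*$ solve \eqref{pin} with $b=0$, with the same noise as $u_N$, and with the datum $X+h^*$ of Lemma \ref{LEM:couple}. It is stationary. Put $F^*=\lambda M_N(u^*)$ and
\[
A_N=1+\|h-h^*\|_{L^2}^2+\int_0^T\big(r(t)^2+\|F^*(t)\|_{L^1}^2\big)dt .
\]
This family is tight by \eqref{total}, \eqref{L2} and Lemma \ref{LEM:couple}.

The difference $w=u_N-u^*$ solves $\LL w+\PN(F_N-F^*)=r$. Since $F_N=e^{\be\PN w}F^*$, we have $(F_N-F^*)\PN w\ge0$. Testing the equation against $w$ therefore gives
\begin{equation}\label{wbound}
\|w\|_{L^\infty_TL^2}^2+\|w\|_{L^2_TH^1}^2+\int_0^T\!\!\int_\M(F_N-F^*)\PN w\les A_N .
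\end{equation}
By distinguishing the cases $\PN w\le R$ and $\PN w>R$, we see that
\[
F_N\le e^{\be R}F^*+\frac{(F_N-F^*)\PN w}{(1-e^{-\be})R}.
\]
Integrating over $I\times\M$ proves (i).

For any value of $b$, Duhamel's formula for \eqref{pin} reads
\begin{equation}\label{Duh}
u^*(t)=X_t+S(t)h^*+\bar W(t)+\tfrac12\I J_N(t)-\int_0^tr\,dt'-\I\PN F^*(t).
\end{equation}
For $-1<s<0$, the function $t^{-\frac{1+s}2}$ belongs to $L^2(0,T)$. By \eqref{smooth}, the last term in \eqref{Duh} is thus $O(A_N^{1/2})$ in $C([0,T];H^s)$. Its expected $L^2$ norm at a fixed time is $O(1)$, by \eqref{smooth} and stationarity. Together with \eqref{wbound}, this proves (ii).

For (iii), put $\om=\om_{N,0}$ and $y=u_N-\E_0\phi$. By \eqref{mean0}, $\LL y+\PN(F_N-\frac12\om)=\xi+\E r$, and $\E r$ is a bounded constant. For smooth $\psi$, it follows that
\begin{equation}\label{test}
\int_0^t\jb{\PN(F_N-\tfrac12\om),\psi}\,dt'=\jb{y(0)-y(t)+W(t)+t\E r,\psi}+\frac1{4\pi}\int_0^t\jb{y,\Delta\psi}\,dt' .
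\end{equation}
Split $y=w+(u^*-\E_0\phi)$. By \eqref{wbound}, the terms containing $w$ are $O(A_N^{1/2}\|\psi\|_{H^1})$. By \eqref{Harge},
\[
\E\jb{u^*(t)-\E_0\phi,g}^2\les\|g\|_{H^{-1}}^2,\qquad g\in C^\infty(\M).
\]
Hence all the other terms on the right of \eqref{test} are $O(\|\psi\|_{H^1})$ in $L^2(\Prob)$, uniformly in $t\le T$.

Now take $\psi=\psi_j^\ell$, whose $H^1$ norm is at most $1/j$. For fixed $j$, $\PN\psi_j^\ell\to\psi_j^\ell$ uniformly, and $\psi_j^\ell$ lies between the indicator functions of two balls centred at $x_\ell$. By \eqref{up}, \eqref{low} and the positivity of $\om$,
\[
\lim_{j\to\infty}\limsup_{N\to\infty}\big|\tfrac12\jb{\PN\om,\psi^\ell_j}-\alpha_\ell\big|=0 .
\]
This proves (iii).
\end{proof}

\subsection{Construction of the dynamics}
\begin{proof}[Proof of Theorem \ref{THM:GWP}]
\textbf{Step 1: the linear solution.} The solution of $\LL\Psi_N=\frac12J_N+\xi$ with datum $u_0$ is $\Psi_N(t)=X_t+z_N(t)$, where
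\[
z_N(t)=S(t)h+\bar W(t)+\tfrac12\I J_N(t).
\]
Likewise $\Psi(t)=X_t+z(t)$, with $J$ in place of $J_N$. For $t>0$, both $\PN z_N(t)$ and $\PN z(t)$ converge to $z(t)$ in $C^\infty(\Mo)$. Put
\[
\Theta^N_t=M_N(\Psi_N(t)),\qquad\Theta_t=e^{\be z(t)}M(X_t)\quad\text{on }\Mo .
\]
By Proposition \ref{PROP:GMC} and stationarity, $\|M_N(X_t)-M(X_t)\|_*\to0$ in $dt\otimes\Prob$-measure. Also $\|g\theta\|_*\les\|g\|_{C^1}\|\theta\|_*$ for smooth $g$. Thus every subsequence has a further subsequence along which \eqref{H1} holds almost surely, both for $\Theta^N$ and for $M_N(\Psi)$. In particular, Proposition \ref{PROP:uniq} gives pathwise uniqueness. It suffices to prove convergence along such a subsequence.

\smallskip\noindent
\textbf{Step 2: convergence.} The remainder $v_N=\Psi_N-u_N$ satisfies $v_N=\I\PN F_N$ and $F_N=\lambda e^{-\be\PN v_N}\Theta^N$. By Proposition \ref{PROP:apriori} (iii), we can choose $j_i\to\infty$ and then $i(N)\to\infty$ such that $\Prob(\eps_{N,j_i}>2^{-i})\le2^{-i}$ for all $i\le i(N)$. For integers $R\ge1$, set
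\[
\Omega_{N,R}=\big\{A_N\le R,\ \text{and }\eps_{N,j_i}\le2^{-i}\text{ for }R\le i\le i(N)\big\}.
\]
Then $\inf_N\Prob(\Omega_{N,R})\to1$ as $R\to\infty$. Hence, along any subsequence, almost every sample belongs to infinitely many $\Omega_{N,R}$ for some $R$.

For such a sample, Proposition \ref{PROP:apriori} (i) shows that Proposition \ref{PROP:stab} applies along these values of $N$. So \eqref{rem} almost surely has a solution $v$. Moreover, for each $R$,
\[
\ind_{\Omega_{N,R}}\|v_N-v\|_{C([0,T];H^{-2})}\longrightarrow0\qquad\text{almost surely.}
\]
It follows that $(v_N)$ is Cauchy in probability and that its limit is $v$. By \eqref{smooth}, $\Psi_N-\Psi\to0$ in $C([0,T];L^2)$. Thus $u_N\to u:=\Psi-v$ in probability in $C([0,T];H^{-2})$. Interpolation with Proposition \ref{PROP:apriori} (ii) gives convergence in $C([0,T];H^s)$ for all $s<0$.

\smallskip\noindent
\textbf{Step 3: the limit equation.} If all $a_\ell\le Q$, then $\alpha_\ell=0$, and \eqref{rem} is the requirement of Definition \ref{DEF}. The last claim of (i) follows from Lemma \ref{LEM:prod}, since $M_N(u)=e^{-\be\PN v}M_N(\Psi)$.

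For general weights, put $p=\I(\sum_\ell\alpha_\ell\dl_{x_\ell})$. This function is smooth on $\Mo$, and we have $\Psi^\flat=\Psi-p$ and $\Theta^\flat=e^{-\be p}\Theta$. Hence $u=\Psi^\flat-(v-p)$, and
\[
v-p=\I\big(\lambda e^{-\be v}\Theta\big)=\I\big(\lambda e^{-\be(v-p)}\Theta^\flat\big).
\]
So $u$ solves \eqref{SQE} with the reduced weights.
\end{proof}

\begin{remark}
By Proposition \ref{PROP:apriori} (ii), $u(t_0)-X_{t_0}\in L^2$ almost surely for each $t_0$. Thus $u(t_0)$ is admissible for the noise after time $t_0$. Restarting at $t_0$ subtracts the function $S(t)v(t_0)$, which is smooth for $t>0$, from both $\Psi$ and $v$. This leaves $e^{-\be v}\Theta$ unchanged. By uniqueness, the solutions have the flow property, and hence the Markov property.
\end{remark}

\section{Proof of Theorem \ref{THM:inv}}\label{SEC:inv}

If $\sigma^\flat\le0$, the positivity of the nonlinearity gives $\bar u(t)\le\bar u_0+\bar W(t)$. Since $\bar W$ is a Brownian motion, the laws of $\bar u(t)$, $t\ge0$, are not tight, and $u$ is not stationary. In the rest of this section we assume \eqref{Seib}. In particular $\sigma\ge\sigma^\flat>0$.

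\subsection{The zero mode}
\begin{lemma}\label{LEM:zero}
We have $\limsup_N\int\bar\phi^2\,d\rho_N<\infty$.
\end{lemma}

\begin{proof}
Let $p_N$ be the density of the noisy observation $b$ from the proof of Lemma \ref{LEM:trunc}. It is log-concave and bounded by $(2\pi\kappa)^{-1/2}$, and
\[
(\log p_N)'(b)=\kappa^{-1}(\E_b\bar\phi-b)=\sigma-|\om_{N,b}| .
\]
By \eqref{total}, there is $b_-$ such that $(\log p_N)'(b_-)\ge\sigma^\flat/2$ for all large $N$. We claim that there is also $b_+$ such that $(\log p_N)'(b_+)\le-1$ for all large $N$. By concavity, these two bounds give uniform exponential tails for $p_N$, and the lemma follows.

Suppose that the claim is false. Then there is a sequence of pairs $(N,b)$, with both entries tending to $+\infty$, along which $|\om_{N,b}|\le\sigma+1$. Let $u^*$ be the corresponding stationary solutions of \eqref{pin} on $[0,2]$, with data $X+h^*$ as in Lemma \ref{LEM:couple}. Put $F^*=\lambda M_N(u^*)$ and $v^*=\I\PN^2F^*$. The expectations of $|F^*|$, $\|h^*-b\|_{L^2}$ and $\int_0^2|r|\,dt$ are bounded along the sequence.

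Fix a nonzero $\chi\in C_c^\infty(\Mo)$ with $0\le\chi\le1$. By \eqref{Duh},
\[
\PN u^*(t)\ge\PN X_t+b-v^*(t)-Y\qquad\text{on }[1,2]\times\operatorname{supp}\chi,
\]
where the random constants $Y\ge0$ have bounded expectation. Therefore
\begin{equation}\label{small}
\int_1^2\jb{M_N(X_t),\chi e^{-\be v^*(t)}}\,dt\le\lambda^{-1}e^{\be(Y-b)}|F^*|\longrightarrow0\qquad\text{in probability.}
\end{equation}

Let $0<\eps<1$ and $g=1-e^{-\eps v^*}$. By Lemma \ref{LEM:pot} and the inequality $g^2\le\eps v^*$, we have $\E\int_0^2\|g\|_{H^1}^2dt\les\eps$. Also $1\le2g+2^{\be/\eps}e^{-\be v^*}$ pointwise. Hence, for any $N'$,
\begin{align*}
\jb{M_N(X_t),\chi}&\le2\|g(t)\|_\A\|M_N(X_t)-M_{N'}(X_t)\|_*+2\|g(t)\|_{L^2}\|M_{N'}(X_t)\|_{L^2}\\
&\quad+2^{\be/\eps}\jb{M_N(X_t),\chi e^{-\be v^*(t)}} .
\end{align*}
Take limits in $dt\otimes\Prob$-measure on $[1,2]$: first along the sequence, then as $\eps\to0$, and then as $N'\to\infty$. By \eqref{small} and Proposition \ref{PROP:GMC}, the right-hand side tends to zero. Thus $\jb{M(X),\chi}=0$ almost surely. This is impossible, since $M(X)$ has full support.
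\end{proof}

\subsection{Invariance of the LQG measure and convergence to equilibrium}
By Lemmas \ref{LEM:zero} and \ref{LEM:trunc}, there is $\gamma>0$ such that $\gamma_N\ge\gamma$ for all large $N$. By Lemma \ref{LEM:couple}, $\rho_N$ is the law of $X+h_N$, where $\E\|h_N\|_{H^{1/2}}$ is bounded for large $N$. In particular, $(h_N)$ is tight in $L^2$.

\smallskip\noindent
\textbf{Step 1: convergence of $\rho_N$, and proof of (iii).} Let $u_0=X+h$ be admissible, and let $f\in C_b(H^s)$ with $|f|\le1$. The function $g=\TT^N_tf-\int f\,d\rho_N$ satisfies $|g|\le2$ and $\|g\|_{L^2(\rho_N)}\le e^{-\gamma t}$. Apply Lemma \ref{LEM:trunc} (iii) to $g$ at the points $X+h$ and $X+h_N$, and use the invariance of $\rho_N$. For every $R>0$, this gives
\[
\Big|\E f(u_N(t+1))-\int f\,d\rho_N\Big|\le\E\big|\TT_1^Ng(X+h)\big|\le2\,\Prob\big(\|h-h_N\|_{L^2}>R\big)+e^{R^2/2-\gamma t}.
\]
So the total variation distance between the law of $u_N(t)$ and $\rho_N$ tends to zero as $t\to\infty$, uniformly for large $N$.

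For fixed $t$, the law of $u_N(t)$ converges weakly, by Theorem \ref{THM:GWP}. Hence $(\rho_N)$ is a Cauchy sequence for the Prokhorov metric on $H^s$. Call its limit $\rho$. Letting $N\to\infty$ in the last display proves (iii). Since $u$ depends only on the reduced weights, so does $\rho$.

The same argument gives convergence to $\rho$ when $\rho_N$ is formed with any weights $a_\ell^N\to a_\ell$. By a diagonal argument, $\rho$ depends continuously on the weights.

\smallskip\noindent
\textbf{Step 2: proof of (ii).} For $h\in L^2$, let $\Phi_N(h)\in C([0,T];H^s)$ be the solution of \eqref{SQEN} with datum $X+h$. It is a measurable function of $(X,\xi)$, and it is $1$-Lipschitz in $h$. Apply Theorem \ref{THM:GWP} on a countable dense subset of $L^2$. We obtain a random $1$-Lipschitz map $\Phi$, again a function of $(X,\xi)$, such that $\Phi_N\to\Phi$ uniformly on compact subsets of $L^2$, in probability. Thus $\Phi(h)$ is the limit solution also when $h$ is random. By tightness, $\Phi_N(h_N)-\Phi(h_N)\to0$ in probability.

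Along a subsequence, $(X,h_N,\xi)$ converges in law to a triple $(X,h_\infty,\xi)$, and $X+h_\infty$ is an admissible datum with law $\rho$. By Lusin's theorem and the Lipschitz bound, the map $(X,\xi,h)\mapsto\Phi(h)$ is continuous when $(X,\xi)$ is restricted to a suitable compact set, of probability arbitrarily close to one. The law of $(X,\xi)$ does not depend on $N$, so $\Phi(h_N)\to\Phi(h_\infty)$ in law.

The solution with initial law $\rho$ is therefore a limit in law of the stationary reversible processes $\Phi_N(h_N)$. It inherits both properties. By Lemma \ref{LEM:trunc} (iv), it also inherits the covariance bound for $f,g\in C_b(H^s)$. This bound extends to $L^2(\rho)$ by density.

\smallskip\noindent
\textbf{Step 3: identification of $\rho$.} Suppose that $\max_\ell a_\ell<Q$. Put $H=2\pi\sum_\ell a_\ell G(x_\ell,\cdot)$ and
\[
\Y_N=\int_\M e^{\be\PN^2H}M_N(X)\,dx,\qquad\Y=\int_{\Mo}e^{\be H}dM(X).
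\]
Choose $0<\dl<Q-\max_\ell a_\ell$, and take $q$ as in Lemma \ref{LEM:ball}. The contribution of $B(x_\ell,e^{-k})$ to $\Y_N$ has $q$-th moment at most $C\sum_{j\ge k}e^{-q\be(Q-\dl-a_\ell)j}$. Together with Lemma \ref{LEM:weak}, this shows that $\Y_N\to\Y\in(0,\infty)$ in probability.

By the Cameron--Martin theorem, $\int f\,d\rho_N$ is proportional to the right-hand side of
\begin{equation}\label{LQG}
\int f\,d\rho=\frac1{\mathcal Z}\iint f(X+c+H)\exp\Big(\sigma c-\frac Q{4\pi}\jb{\Rg,X}-\nu e^{\be c}\Y\Big)d\mu(X)\,dc,
\end{equation}
with $\PN H$ and $\Y_N$ in place of $H$ and $\Y$. If $f\in C_b(H^s)$ vanishes for large $|\bar\phi|$, these integrals converge by dominated convergence. We already know that $\rho_N$ converges to a probability measure. Hence the normalizing constants converge to some $\mathcal Z\in(0,\infty)$, and \eqref{LQG} holds. This is the expression for the LQG measure in \cite{DKRV,DRV,GRV,ORTW}, up to the convention for the multiplicative constant in the chaos. The proof of Theorem \ref{THM:inv} is complete.\qed

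\appendix
\section{Remarks on the Wick renormalization for \texorpdfstring{$\be\ge2$}{beta at least 2}}\label{SEC:A}

The following result shows that the renormalization of \cite{ORTW}, without the factor $\zeta_N$, gives an interacting limit exactly when $\be<2$.

\begin{proposition}
Let $\be\ge2$, and take $\zeta_N=1$ in \eqref{MN}. Then, for all weights, every admissible datum and every $s<0$, the solution $u_N$ of \eqref{SQEN} converges in probability in $C([0,T];H^s)$ to the solution of the linear equation $\LL u=\frac12J^\flat+\xi$.
\end{proposition}

\begin{proof}
The bound \eqref{moment} was proved for all $\be\ge2$. With $\zeta_N=1$, it shows that $M_N(X)(\M)\to0$ in probability. Thus the convergence in Proposition \ref{PROP:GMC} holds with $M(X)=0$. The proofs of Lemma \ref{LEM:ball} and Proposition \ref{PROP:mass} are unchanged, and Section \ref{SEC:GWP} does not use the full support of $M(X)$. Hence $u_N\to\Psi-v$, where $v$ solves \eqref{rem} with $\Theta=0$. This limit is $\Psi^\flat$.
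\end{proof}

\end{document}
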